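\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\renewcommand{\L}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\renewcommand{\P}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathcal R}
\newcommand{\Z}{\mathcal Z}
\newcommand{\sE}{\mathscr E}
\newcommand{\sG}{\mathscr G}
\newcommand{\sP}{\mathscr P}
\newcommand{\sS}{\mathscr S}
\newcommand{\sU}{\mathscr U}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fr}{\mathfrak r}
\newcommand{\F}{\mathbf F_2}
\newcommand{\ca}{\curvearrowright}
\newcommand{\bt}{\mathbin{\bar\otimes}}
\newcommand{\op}{{\rm op}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Cart}{{\rm Cart}}
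\newcommand{\Adm}{{\rm Adm}}
\newcommand{\EL}{{\rm EL}}
\newcommand{\GL}{{\rm GL}}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Rigidity for Cartan subalgebras.\\ II$_1$ factors with exactly $n$ Cartan subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent For every integer $n\geq 2$ we construct a II$_1$ factor which has exactly $n$ Cartan subalgebras up to unitary conjugacy. The factor can be chosen to have property (T) or, alternatively, so that no two of these subalgebras are conjugate by an automorphism. The proof combines a local-to-global argument along overlapping cliques, reminiscent of work of Chifan, Davis and Drimbe on graph products, with an encoding of the Cartan subalgebras of the hyperfinite II$_1$ factor by pure states of a UHF algebra.
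\end{abstract}

\section{Introduction}

Regular maximal abelian subalgebras of II$_1$ factors, now called Cartan subalgebras, were singled out by Dixmier \cite{Di54}. The basic example is $L^\infty(X)$ inside the factor of a free ergodic probability measure preserving (pmp) action on $X$. Feldman and Moore \cite{FM77} showed that every Cartan subalgebra comes from a measured equivalence relation with a $2$-cocycle. To list the Cartan subalgebras of a factor is therefore to list the ways in which it arises from ergodic theory.

Such a list is available for many factors, but it is then empty or has a single entry. Voiculescu proved that the free group factors have no Cartan subalgebra \cite{Vo96}, and Ozawa and Popa found the first factors with only one, up to unitary conjugacy \cite{OP10a}. Deformation/rigidity theory has since produced large classes of both kinds \cite{CS13,PV14a,PV14b,Io15}.

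Much less is known when uniqueness fails. Connes and Jones constructed a factor with two Cartan subalgebras that are not conjugate by an automorphism \cite{CJ82}. Further examples, based on Pontryagin duality, were given in \cite{OP10b,SV12}, and the conjugacy relation can be very complicated \cite{SV12,Sp18}. These results bound the number of Cartan subalgebras from below. The work closest to an exact finite count is that of Krogager and Vaes \cite{KV17}. They obtained factors with exactly $2^n$ \emph{group measure space} Cartan subalgebras up to unitary conjugacy, and factors with exactly $n$ of them up to automorphisms. Their argument uses the dual coaction of a crossed product decomposition and does not apply to the other Cartan subalgebras.

In this paper we construct factors with exactly $n$ Cartan subalgebras for every $n\geq2$. To our knowledge, the existence of such a factor was open for each of these values of $n$; see Popa's problem list \cite{Po13} and the introduction of \cite{KV17}.

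\subsection{Statements of the main results}

All factors in this paper have separable predual. We write $\Cart(\M)$ for the set of unitary conjugacy classes of Cartan subalgebras of a II$_1$ factor $\M$. Unitary conjugacy is a Borel equivalence relation \cite{SV12}, so by Silver's dichotomy $\Cart(\M)$ is countable or has the cardinality of the continuum. As recalled above, the values $0$ and $1$ occur. Our first result shows that all the remaining values occur too.

\begin{main}\label{A}
Let $\kappa\in\{2,3,\ldots\}\cup\{\aleph_0,2^{\aleph_0}\}$.
\begin{enumerate}
\item There is a II$_1$ factor with property (T) which has exactly $\kappa$ Cartan subalgebras up to unitary conjugacy.
\item There is a II$_1$ factor which has exactly $\kappa$ Cartan subalgebras up to unitary conjugacy, no two of them conjugate by an automorphism.
\end{enumerate}
\end{main}

The two parts are proved with different factors, built from the same combinatorial data. A \emph{clique system} $\sG=(I;\sP_1,\ldots,\sP_p;\sE)$ consists of the following:
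\begin{itemize}
\item a countably infinite set $I$ of vertices;
\item partitions $\sP_1,\ldots,\sP_p$ of $I$, where $p\geq1$, into finite sets called \emph{cliques}, such that the cliques in any one partition have pairwise different cardinalities;
\item a set $\sE$ of \emph{arrows}, that is, ordered pairs of distinct vertices, such that no vertex belongs to two arrows.
\end{itemize}
A subset $S\subset I$ \emph{splits} a clique if the clique meets both $S$ and $I\setminus S$. An arrow $(i,j)$ \emph{leaves} $S$ if $i\in S$ and $j\notin S$. We call $S$ \emph{admissible} if it splits only finitely many cliques and only finitely many arrows leave it. We denote by $\Adm(\sG)$ the set of admissible subsets modulo finite symmetric difference. Finally, $\sG$ is \emph{finitely based} if there is a finite set $I_0\subset I$ such that, moving inside cliques and forward along arrows, one can get from $I_0$ to any vertex and from any vertex to $I_0$.

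We realize the hyperfinite II$_1$ factor $\R$ as the tensor product of copies of $M_2(\mathbb C)$ indexed by $I\times\{1,2,3\}$. Let $X_{i,a}$ and $Z_{i,a}$ be the matrices
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ placed at $(i,a)$. Every $S\subset I$ defines a Cartan subalgebra of $\R$,
\begin{equation}\label{AS}
\A_S=\{X_{i,a},\,Z_{j,a}\ :\ i\in S,\ j\notin S,\ 1\leq a\leq3\}''.
\end{equation}
The main step towards Theorem \ref{A} is the following computation of fixed points in $\Cart(\R)$.

\begin{main}\label{B}
For every clique system $\sG$ there is an action of a property (T) group $\Lambda$ on $\R$ such that the fixed points of $\Lambda$ in $\Cart(\R)$ are exactly the classes of the subalgebras $\A_S$ with $S$ admissible. These fixed points are in bijection with $\Adm(\sG)$.
\end{main}

The plan of the proof resembles that of the paper \cite{CDD25} of Chifan, Davis and Drimbe on graph product factors over cycles of cliques. There, property (T) locates each clique algebra separately, with its own conjugating unitary, and the intersections of consecutive cliques are then used to reconcile these local conclusions. We unroll the cycle into an infinite chain and let one property (T) group act on the odd cliques and another on the even ones. Each group alone determines an invariant Cartan subalgebra up to a choice between $X$ and $Z$ on each of its cliques. The intersections force these choices to agree, so that two Cartan subalgebras survive on each chain. Arrows between chains give the other values of $\kappa$.

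The local step needs a different tool from that of \cite{CDD25}, because our clique algebras are finite dimensional. Moreover, the unitaries which conjugate a Cartan subalgebra $\A\subset\R$ to its translates need not form a cocycle. We avoid these unitaries altogether. We attach to $\A$ a pure state of a UHF algebra, obtained from the space of quadruples of equivalent points of its equivalence relation. The equivalence class of this state is a complete invariant for the unitary conjugacy class of $\A$, and property (T) can be applied to the state directly.

The structure theorem of Popa and Vaes \cite{PV14b} then lets us pass to crossed products.

\begin{main}\label{C}
Let $\sG$ be a clique system. There is a II$_1$ factor $\M\supset\R\bt L^\infty(Y)$ such that $S\mapsto\A_S\bt L^\infty(Y)$ induces a bijection from $\Adm(\sG)$ onto $\Cart(\M)$. One can choose $\M$ so that $\Aut(\M)$ acts trivially on $\Cart(\M)$. If $\sG$ is finitely based, one can instead choose $\M$ with property (T).
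\end{main}

For instance, with one partition and no arrows, the Cartan subalgebras of $\M$ are classified by the subsets of $\mathbb N$ modulo finite sets. Theorem \ref{B} also yields factors in which the Cartan subalgebra is unique up to automorphisms, but falls into finitely many unitary conjugacy classes.

\begin{mcor}\label{Dcor}
For every $k\geq1$ there is a II$_1$ factor which has exactly $2^k$ Cartan subalgebras up to unitary conjugacy, all of them conjugate by automorphisms.
\end{mcor}

\section{Preliminaries}

\subsection{Terminology}

Von Neumann algebras are denoted by calligraphic letters and C$^*$-algebras by Gothic capitals. For a tracial von Neumann algebra $(\M,\tau)$ we write $\sU(\M)$ for the unitary group and $E_\Q$ for the trace preserving conditional expectation onto a subalgebra $\Q$. A partial isometry $w$ \emph{normalizes} an abelian subalgebra $\A$ if $w^*w,ww^*\in\A$ and $w\A w^*=\A ww^*$. We write $\A\sim\A_1$ if two subalgebras are unitarily conjugate. The field with two elements is $\F$.

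A pmp action $H\ca(Y,\nu)$ has \emph{spectral gap} if there are a finite set $F\subset H$ and $c>0$ such that
\begin{equation}\label{gap}
\Big\|f-\int f\,d\nu\Big\|_2^2\leq c\sum_{g\in F}\|f\circ g-f\|_2^2\qquad\text{for all }f\in L^2(Y).
\end{equation}
The same inequality then holds for Hilbert space valued functions. An action of a non-amenable group has spectral gap if its representation on $L^2(Y)\ominus\mathbb C1$ is weakly contained in the regular representation.

\subsection{Popa's intertwining techniques}

\begin{thm}[\cite{Po06b}]\label{corner}
Let $\P,\Q\subset(\M,\tau)$ be von Neumann subalgebras and let $\sU\subset\sU(\P)$ be a group generating $\P$. The following conditions are equivalent, and we write $\P\prec_\M\Q$ when they hold.
\begin{enumerate}
\item There are projections $p\in\P$, $q\in\Q$, a normal $*$-homomorphism $\theta:p\P p\to q\Q q$ and a non-zero partial isometry $v\in q\M p$ with $\theta(x)v=vx$ for all $x\in p\P p$.
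\item No sequence $u_n\in\sU$ satisfies $\|E_\Q(xu_ny)\|_2\to0$ for all $x,y\in\M$.
\item The bimodule $L^2(\M)\otimes_\Q L^2(\M)=L^2\langle\M,e_\Q\rangle$ has a non-zero $\P$-central vector.
\end{enumerate}
\end{thm}

We also use three standard facts.
\begin{enumerate}
\item[(F1)] If $\A,\A_1$ are Cartan subalgebras of a II$_1$ factor $\M$ and $\A\prec_\M\A_1$, then $\A\sim\A_1$ \cite[Theorem A.1]{Po06a}.
\item[(F2)] If $\P\prec_\M\Q$, then $\Q'\cap\M\prec_\M\P'\cap\M$ \cite[Lemma 3.5]{Va08}.
\item[(F3)] In a tracial von Neumann algebra, every projection is equivalent to a projection in any given maximal abelian subalgebra \cite{Ka84}.
\end{enumerate}

\subsection{Two results of Popa and Vaes}

\begin{thm}[\cite{PV14b}]\label{PVhyp}
Let $\Gamma$ be a non-amenable subgroup of a hyperbolic group and let $\M$ be the crossed product of a tracial von Neumann algebra $\B$ by a trace preserving cocycle action of $\Gamma$. If $\P\subset\M$ is amenable and regular, then $\P\prec_\M\B$.
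\end{thm}

\begin{proof}
We recall the usual reduction to genuine actions. Define $\Delta:\M\to\M\bt\L(\Gamma)$ by $\Delta(bu_g)=bu_g\otimes\lambda_g$. By \cite[Theorem 1.4]{PV14b}, either $\Delta(\P)\prec\M\otimes1$, or the algebra generated by the normalizer of $\Delta(\P)$ is amenable relative to $\M\otimes1$. In the second case $\M\bt\mathbb B(\ell^2\Gamma)$ has a $\Delta(\M)$-central state. Its restriction to $\ell^\infty(\Gamma)$ is an invariant mean, which is impossible. In the first case the Fourier coefficients of a sequence in $\sU(\P)$ cannot all tend to zero, so $\P\prec_\M\B$.
\end{proof}

\begin{thm}[{\cite[Section 3 and Theorem 4.1]{PV10}}]\label{PVfree}
The free group $\Gamma$ on generators $a,b,g_1,g_2,\ldots$ has a free ergodic pmp action on $Y=\mathbb T^2$ with the following properties.
\begin{enumerate}
\item The subgroup $\langle a,b\rangle$ acts through an embedding into ${\rm SL}_2(\mathbb Z)$.
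\item The infinite amplification of the orbit equivalence relation has no outer automorphisms.
\end{enumerate}
\end{thm}

By (1) the action of $\langle a,b\rangle$ has spectral gap, since the stabilizers of non-zero vectors of $\mathbb Z^2$ are amenable. By (2), every isomorphism $\psi:Y_1\to Y_2$ between the restrictions of the orbit equivalence relation to non-negligible subsets satisfies $\psi(y)\in\Gamma y$ almost everywhere.

\subsection{Pure states of UHF algebras}

Let $\fB=\bigotimes_{l\geq1}\fB_l$ be a C$^*$-tensor product of matrix algebras. We use the notations $\fB_{\leq m}$, $\fB_{>m}$ and $\fB_{(m,m']}$ for the partial tensor products. For a functional $\varphi$ we denote by $\|\varphi\|_{>m}$ the norm of its restriction to $\fB_{>m}$. Two pure states are \emph{equivalent} if their GNS representations are. The following is a form of Powers' criterion \cite{Pw67}.

\begin{lem}\label{powers}
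Let $\varphi,\psi$ be pure states of $\fB$. If they are equivalent, then $\|\varphi-\psi\|_{>m}\to0$. Otherwise $\|\varphi-\psi\|_{>m}=2$ for all $m$.
\end{lem}

\begin{proof}
In the first case $\psi=\varphi\circ\ad(u)$ for a unitary $u\in\fB$, by Kadison's transitivity theorem, and $u$ is a norm limit of unitaries in $\bigcup_m\fB_{\leq m}$. For the second case, note that an irreducible representation of $\fB$ is the tensor product of the irreducible representation of $\fB_{\leq m}$ with an irreducible representation of $\fB_{>m}$. Hence the restrictions of $\varphi$ and $\psi$ to $\fB_{>m}$ are disjoint, and so they are at distance $2$.
\end{proof}

For density matrices $\rho,\rho_1$ we will use the Powers--St\o rmer inequalities
\begin{equation}\label{PS}
\|\rho^{1/2}-\rho_1^{1/2}\|_{\rm HS}^2\leq\|\rho-\rho_1\|_1\leq2\|\rho^{1/2}-\rho_1^{1/2}\|_{\rm HS}.
\end{equation}

\section{Clique systems built from chains of cliques}

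In this section we produce the clique systems needed for Theorem \ref{A}. A subset $L$ of a partially ordered set is a \emph{lower set} if $t\in L$ and $s\leq t$ imply $s\in L$.

\begin{prop}\label{poset}
Let $T$ be a non-empty countable partially ordered set. There is a clique system $\sG$ on $I=T\times\mathbb N$ such that $L\mapsto L\times\mathbb N$ induces a bijection from the lower sets of $T$ onto $\Adm(\sG)$. If $T$ has a least and a greatest element, then $\sG$ is finitely based.
\end{prop}

\begin{proof}
Let $\mathbb N=\{1,2,\ldots\}$ and choose pairwise disjoint infinite sets $N_t\subset\mathbb N$, $t\in T$. For a fixed $t$, choose inductively integers $0=r_{-1}=r_0<r_1<r_2<\cdots$ such that the numbers $r_l-r_{l-2}$, $l\geq1$, are distinct elements of $N_t$. Put
\[
C_{t,l}=\{t\}\times\{r\in\mathbb N: r_{l-2}<r\leq r_l\},\qquad l\geq1.
\]
These sets form a chain: $C_{t,l}$ meets $C_{t,l'}$ exactly when $|l-l'|\leq1$. Any two consecutive points of the ray $\{t\}\times\mathbb N$ lie in a common $C_{t,l}$. Let $\sP_1$ consist of all $C_{t,l}$ with $l$ odd, and $\sP_2$ of those with $l$ even. Each is a partition of $I$ into sets of pairwise different cardinalities. Finally, choose disjoint arrows so that infinitely many go from the ray of $t$ to the ray of $s$ whenever $s<t$, and there are no others.

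An admissible set separates only finitely many pairs of consecutive points. Hence it differs by a finite set from $L\times\mathbb N$, for a unique $L\subset T$. Admissibility is not affected by finite changes, and $L\times\mathbb N$ is admissible exactly when $L$ is a lower set. For the last assertion, let $I_0$ consist of a vertex in the ray of the least element and a vertex in the ray of the greatest element.
\end{proof}

\section{Property (T) groups associated with clique systems}\label{groups}

Throughout this section $\sG=(I;\sP_1,\ldots,\sP_p;\sE)$ is a fixed clique system.

\subsection{The action on the hyperfinite factor}

For a unital ring $\fr$, let $\EL_3(\fr)$ be the group generated by the elementary matrices $e_{ab}(t)$, where $a\neq b$ and $t\in\fr$. It acts on columns with entries in a left $\fr$-module by $v\mapsto gv$, and on rows with entries in a right $\fr$-module by $w\mapsto wg^{-1}$.

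\begin{thm}[\cite{Ka07,EJ10}]\label{EL}
Let $\fr$ be a finitely generated unital ring and let $N_1,N_2$ be finitely generated left and right $\fr$-modules, respectively. Then $(N_1^3\oplus N_2^3)\rtimes\EL_3(\fr)$ has property (T).
\end{thm}

Indeed, $\EL_3(\fr)$ has property (T) by \cite[Theorem 1.1]{EJ10}, and the pair $(\fr^3\rtimes\EL_3(\fr),\fr^3)$ has relative property (T) by \cite{Ka07}, for rows as well as for columns. The subgroup $N_1^3\oplus N_2^3$ is a finite sum of equivariant images of $\fr^3$. Groups of this form were used recently by Suzuki to construct property (T) factors with non-trivial fundamental group; see \cite[Proposition 2.4]{Su26}.

Let $\fr$ be the free unital $\F$-algebra on generators $s_1,t_1,\ldots,s_p,t_p,e$. We represent it by $I\times I$ matrices over $\F$ with finitely many non-zero entries in each row and column. The matrices $s_k$ and $t_k$ are block diagonal for the partition $\sP_k$. On each $C\in\sP_k$ they are a cyclic permutation of $C$ and a diagonal matrix unit, so they generate the full matrix ring $M_C(\F)$. The matrix $e$ has entry $1$ at $(j,i)$ for every arrow $(i,j)$, and $0$ elsewhere. Let $\fr_k$ be the unital subring generated by $s_k,t_k$. Put
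\[
\Lambda=(\fr^3\oplus\fr^3)\rtimes\EL_3(\fr),\qquad
\Lambda_k=(\fr_k^3\oplus\fr_k^3)\rtimes\EL_3(\fr_k)<\Lambda,
\]
where the first summands consist of columns and the second of rows. All these groups have property (T).

Let $V$ be the group of pairs $(a,b)$, where $a$ is a finitely supported column and $b$ a finitely supported row over $\F$, both indexed by $I\times\{1,2,3\}$. Denote by $X^a$ and $Z^b$ the corresponding products of the matrices $X_{i,\cdot}$ and $Z_{i,\cdot}$. The \emph{Pauli unitaries} $X^aZ^b$ form an orthonormal basis of $L^2(\R)$, and $Z^bX^a=(-1)^{ba}X^aZ^b$. They generate the UHF algebra $\fA=\bigotimes M_2(\mathbb C)\subset\R$.

Let $\mathbf 1\in\F^I$ be the column all of whose entries are $1$. For $g\in\EL_3(\fr)$ and $(v,w)\in\fr^3\oplus\fr^3$ we set
\begin{equation}\label{action}
\alpha_g(X^aZ^b)=X^{ga}Z^{bg^{-1}},\qquad
\alpha_{(v,w)}(X^aZ^b)=(-1)^{bv\mathbf 1+\mathbf 1^{\rm t}wa}X^aZ^b.
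\end{equation}
These formulas respect the multiplication and the trace. They define an action $\alpha$ of $\Lambda$ on $\R$ which preserves $\fA$. The induced action on $V$ factors through $\EL_3(\fr)$.

\begin{lem}\label{based}
If $\sG$ is finitely based, then $V\rtimes\Lambda$ has property (T).
\end{lem}

\begin{proof}
The left $\fr$-module generated by the basis column at $i\in I$ contains the basis column at every vertex that can be reached from $i$. The right module generated by the basis row at $i$ contains the basis row at every vertex from which $i$ can be reached. So the modules of finitely supported columns and rows are finitely generated. Apply Theorem \ref{EL} to their direct sums with $\fr$.
\end{proof}

\begin{lem}\label{product}
Let $S,S_1\subset I$.
\begin{enumerate}
\item $\A_S\sim\A_{S_1}$ if and only if $S\triangle S_1$ is finite.
\item If $S$ is admissible, then $\alpha_g(\A_S)\sim\A_S$ for all $g\in\Lambda$.
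\item If infinitely many arrows leave $S$, then $\alpha_g(\A_S)\not\sim\A_S$ for $g=e_{12}(e)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u_n$ be Pauli unitaries with pairwise disjoint supports, none of which lies in $\A_S$. For $x,y$ in the algebraic tensor product and $n$ large we have $E_{\A_S}(xu_ny)=E_{\A_S}(xy)E_{\A_S}(u_n)=0$. Thus no subalgebra containing all the $u_n$ is unitarily conjugate to $\A_S$. This proves the forward implication in (1), and the converse is clear. It also proves (3), because $\alpha_g(X_{i,2})=X_{i,2}X_{j,1}$ for every arrow $(i,j)$.

For (2), note that the automorphisms $\alpha_{(v,w)}$ preserve $\A_S$. The group $\EL_3(\fr)$ is generated by the matrices $g=e_{ab}(t)$, where $t$ is $1$ or a generator of $\fr$. Such a $t$ is block diagonal for a partition of $I$ into cliques, arrows or points. Hence $\alpha_g$ is a tensor product of inner automorphisms of matrix algebras. Since $S$ is admissible, on all but finitely many blocks $t$ preserves the space of columns supported in $S$, and therefore also the space of rows supported off $S$. On these blocks $\alpha_g$ preserves the corresponding tensor factor of $\A_S$.
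\end{proof}

\subsection{The finite groups attached to the cliques}

Let $C\subset I$ be finite and non-empty, and put $r=3|C|$ and $d=2^r$. The tensor factor $\R_C$ of $\R$ indexed by $C\times\{1,2,3\}$ is the algebra of operators on $\mathbb C^d=\ell^2(\F^r)$. This space has two real orthonormal bases: the standard basis $(f^0_s)$, and the basis $(f^1_s)$ of normalized characters. Their diagonal algebras $\D^0_C$ and $\D^1_C$ are spanned by the $Z^b$ and by the $X^a$, respectively.

Let $K_C$ be the finite group of real orthogonal matrices generated by the Pauli unitaries of $\R_C$ and the permutation matrices given by $\GL_r(\F)\ca\F^r$. It permutes each of the two bases up to signs. Its image in $\Aut(\R_C)$ is
\[
G_C=(\F^r\oplus\F^r)\rtimes\GL_r(\F).
\]

\begin{lem}\label{dense}
The group $\Lambda_k$ acts on $\R=\bigotimes_{C\in\sP_k}\R_C$ through a homomorphism $\Lambda_k\to\prod_{C\in\sP_k}G_C$ with dense image.
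\end{lem}

\begin{proof}
The ring $\fr_k$ maps onto $M_C(\F)$, the restriction of $\mathbf 1$ to $C$ is non-zero, and $\EL_3(M_C(\F))=\GL_r(\F)$. So \eqref{action} shows that $\Lambda_k$ maps onto each $G_C$. The group $G_C$ is perfect and its only simple quotient is $\GL_r(\F)$. For different $C\in\sP_k$ these simple groups are not isomorphic. By Goursat's lemma and induction, $\Lambda_k$ maps onto every finite subproduct.
\end{proof}

Next we describe the vectors in $(\mathbb C^d)^{\otimes4}$ which are fixed by $u^{\otimes4}$ for all $u\in K_C$. Computations of this type for the Clifford group are familiar in quantum information theory, where they are used to recognize stabilizer states \cite{GNW21}. Let $\Pi$ be the projection onto the fixed vectors. Two of these vectors are
\[
\gamma^i=d^{-1/2}\sum_s f^i_s\otimes f^i_s\otimes f^i_s\otimes f^i_s,\qquad i=0,1.
\]
Let $Q^0$ be the projection, acting on the third and fourth legs, onto the span of the vectors $f^0_s\otimes f^0_s$, and put $Q^1=1-Q^0$. Let $h^i$ be the normalization of $Q^i\gamma^i$ and let $P^i$ be the projection onto $\mathbb Ch^i$. Finally, for $j=2,3,4$, let $\Omega_j$ be the projection, acting on the legs $1$ and $j$, onto the line spanned by $\omega=d^{-1/2}\sum_sf^0_s\otimes f^0_s$.

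\begin{lem}\label{invariants}
We have $\|h^i-\gamma^i\|\leq2d^{-1/2}$. If $d>144$, then every unit vector $\xi$ in a representation of $\mathbb B((\mathbb C^d)^{\otimes4})$ satisfies
\[
\|(\Pi-P^0-P^1)\xi\|\leq12d^{-1/2}+\sum_{j=2}^4\|\Omega_j\xi\|.
\]
\end{lem}

\begin{proof}
We have $Q^0\gamma^0=\gamma^0$ and $\|Q^0\gamma^1\|^2=1/d$, which gives the first assertion. Since $Q^0$ commutes with all $u^{\otimes4}$, the orthogonal unit vectors $h^0,h^1$ are fixed.

The representation $u\mapsto u^{\otimes4}$ is equivalent to conjugation by $u\otimes u$ on $\R_C\otimes\R_C$. The elements fixed by the Pauli unitaries are spanned by the $X^aZ^b\otimes X^aZ^b$, and $\GL_r(\F)$ permutes these. There are five orbits of pairs $(a,b)$: three in which $a$ or $b$ vanishes, and two more distinguished by the value of $ba$. Thus $\Pi$ has rank five.

For $j=2,3,4$, let $\omega_j$ be the fixed unit vector obtained by placing $\omega$ on the legs $1,j$ and again on the two other legs. The inner products between distinct vectors in the list $\omega_2,\omega_3,\omega_4,\gamma^0,\gamma^1$ are equal to $d^{-1}$ or $d^{-1/2}$. Hence the Gram matrix of $\omega_2,\omega_3,\omega_4,h^0,h^1$ has off-diagonal entries of modulus at most $3d^{-1/2}$, and it is within $12d^{-1/2}<1$ of the identity. So these five vectors form a basis of the range of $\Pi$, and the sum of their rank one projections is within $12d^{-1/2}$ of $\Pi$. It remains to note that the projection onto $\mathbb C\omega_j$ is dominated by $\Omega_j$.
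\end{proof}

\section{Rigidity of pure states}

In this section $\fB=\bigotimes_l\fB_l$ is an arbitrary UHF algebra. Our first result says that a pure state whose class is invariant under a dense property (T) subgroup of a compact product group is almost invariant under an open subgroup. The way property (T) enters is similar to Ioana's cocycle superrigidity theorem for profinite actions \cite{Io11}.

\begin{thm}\label{continuity}
For each $l$ let $G_l$ be a finite group acting on $\fB_l$, and let $G=\prod_lG_l$ act on $\fB$ by the product action. Let $H\to G$ be a homomorphism with dense image, where $H$ has property (T). Suppose that $\varphi$ is a pure state which is equivalent to $\varphi\circ g$ for all $g\in H$.

Then for every $\varepsilon>0$ there is $m$ such that $|\varphi(u)|\geq1-\varepsilon$ for every unitary $u\in\fB$ which implements the action of an element of $\prod_{l>m}G_l$.
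\end{thm}

\begin{proof}
By property (T) there are a finite set $F\subset H$ and $c>0$ such that
$\sup_{g\in H}\|g\eta-\eta\|\leq c\max_{g\in F}\|g\eta-\eta\|$
for every vector $\eta$ in a unitary representation of $H$. Apply this to the square root of the density matrix of $\varphi$ on $\fB_{(m,m']}$. The groups $H$ and $G$ induce the same automorphisms of this algebra. Using \eqref{PS} and letting $m'\to\infty$, we get
\[
\sup_{g\in G}\|\varphi\circ g-\varphi\|_{>m}\leq2c\max_{g\in F}\|\varphi\circ g-\varphi\|_{>m}^{1/2}.
\]
The right side tends to $0$ by Lemma \ref{powers}. By the same lemma, $\varphi\circ g$ is equivalent to $\varphi$ for all $g\in G$.

The $G$-orbit of $\varphi$ thus consists of vector states of one representation on a separable Hilbert space. Given $\delta>0$, it can be covered by countably many closed norm balls of radius $\delta$. These balls are weak$^*$ closed, so their preimages in $G$ are closed. By Baire's theorem one of the preimages contains a non-empty open set $O$. Then $\|\varphi\circ g-\varphi\|\leq2\delta$ for all $g\in OO^{-1}$, and this set contains $\prod_{l>m}G_l$ for some $m$. Since $\varphi$ is pure, $\|\varphi\circ\ad(u)-\varphi\|=2(1-|\varphi(u)|^2)^{1/2}$ for every unitary $u\in\fB$. The theorem follows.
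\end{proof}

The second result concerns measurable families of pure states. For actions of property (T) groups, a statement of this kind was proved by Lupini \cite[Theorem F]{Lu26}. We need it under the weaker assumption of spectral gap.

\begin{thm}\label{constant}
Let $H\ca(Y,\nu)$ be a pmp action with spectral gap and let $y\mapsto\varphi_y$ be a weak$^*$ measurable family of pure states of $\fB$. Suppose that $\varphi_{gy}$ is equivalent to $\varphi_y$ for all $g\in H$ and almost all $y$. Then almost all $\varphi_y$ belong to one equivalence class.
\end{thm}

\begin{proof}
Take $F$ and $c$ as in \eqref{gap} and put $\delta_m=\sum_{g\in F}\int\|\varphi_{gy}-\varphi_y\|_{>m}\,d\nu(y)$. By Lemma \ref{powers} and dominated convergence, $\delta_m\to0$. Let $\rho_y$ be the density matrix of $\varphi_y$ on $\fB_{(m,m']}$. Applying \eqref{gap} to $y\mapsto\rho_y^{1/2}$ and using \eqref{PS} twice, we obtain
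\[
\iint\|\rho_y-\rho_z\|_1^2\,d\nu(y)d\nu(z)\leq4\iint\|\rho_y^{1/2}-\rho_z^{1/2}\|_{\rm HS}^2\,d\nu(y)d\nu(z)\leq8c\delta_m.
\]
Letting $m'\to\infty$ gives $\iint\|\varphi_y-\varphi_z\|_{>m}^2\,d\nu(y)d\nu(z)\leq8c\delta_m$. For inequivalent states the integrand equals $4$ for every $m$. Hence almost every pair is equivalent, and Fubini's theorem concludes the proof.
\end{proof}

\section{Invariant Cartan subalgebras of the hyperfinite factor}

We return to the notation of Section \ref{groups}.

\subsection{The pure state of a Cartan subalgebra}

From now on $\fB=\fA\otimes\fA^\op\otimes\fA\otimes\fA^\op$. Let $\A\subset\R$ be any Cartan subalgebra. By \cite{FM77,CFW81} we can identify the inclusion $\A\subset\R$ with $L^\infty(\Sigma,\mu)\subset\L(\sS)$, where $\sS$ is an ergodic pmp equivalence relation on a standard probability space $(\Sigma,\mu)$. An element $x\in\R$ is then a matrix $x(s,t)$ indexed by $(s,t)\in\sS$.

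Let $\sS^{(n)}\subset\Sigma^n$ be the set of $n$-tuples of mutually equivalent points. We equip it with the measure obtained by integrating over one coordinate and counting the others. As $\sS$ preserves $\mu$, the choice of that coordinate is irrelevant. We let $x\in\R$ act on the first and third coordinates of $L^2(\sS^{(4)})$ by its matrix, and we let $x^\op$ act on the second and fourth coordinates by the transposed matrix. These four representations commute. Each is normal, being an amplification of the standard representation. They define a representation $\pi_\A$ of the algebraic tensor product $\R\odot\R^\op\odot\R\odot\R^\op$, and hence of $\fB$.

Let $\xi_\A$ be the indicator function of the diagonal of $\sS^{(4)}$ and let $\varphi_\A$ be its vector state. Explicitly,
\begin{equation}\label{state}
\varphi_\A(x_1\otimes x_2^\op\otimes x_3\otimes x_4^\op)=\int\sum_{t:\,(s,t)\in\sS}x_1(s,t)x_2(t,s)x_3(s,t)x_4(t,s)\,d\mu(s).
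\end{equation}
Suppose that $(w_j)$ are partial isometries normalizing $\A$ with $L^2(\R)=\bigoplus_jw_jL^2(\A)$. The graphs of the associated partial transformations partition $\sS$, so \eqref{state} equals
\begin{equation}\label{intrinsic}
\sum_j\tau\big(E_\A(w_j^*x_1)E_\A(x_2w_j)E_\A(w_j^*x_3)E_\A(x_4w_j)\big).
\end{equation}
In particular, $\varphi_\A$ depends only on the subalgebra $\A$. Letting $\Aut(\R)$ act diagonally on the four legs, we have
\begin{equation}\label{natural}
\varphi_{\theta(\A)}=\varphi_\A\circ\theta^{-1}\qquad\text{for all }\theta\in\Aut(\R).
\end{equation}

For $u\in\sU(\R)$, the unitary $\tilde u=u\otimes(u^*)^\op\otimes u\otimes(u^*)^\op$ implements the diagonal action of $\ad(u)$. We record two consequences of \eqref{state}. First,
\begin{equation}\label{positive}
\varphi_\A(\tilde u)=\int\sum_t|u(s,t)|^4\,d\mu(s)\geq0.
\end{equation}
Second, if $x$ and $y$ are placed on two different legs and $1$ on the others, then the value of $\varphi_\A$ is
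\begin{equation}\label{twolegs}
\int x(s,s)y(s,s)\,d\mu(s)=\tau(E_\A(x)E_\A(y)).
\end{equation}

\begin{prop}\label{complete}
The state $\varphi_\A$ of $\fB$ is pure. Two Cartan subalgebras $\A,\A_1\subset\R$ are unitarily conjugate if and only if $\varphi_\A$ and $\varphi_{\A_1}$ are equivalent.
\end{prop}

\begin{proof}
By normality, $\pi_\A(\fB)''$ contains the four copies of $\R$ and $\R^\op$. The four copies of $\A$ generate the maximal abelian algebra $L^\infty(\sS^{(4)})$. So an operator in $\pi_\A(\fB)'$ is a function on $\sS^{(4)}$. It commutes with the full group of $\sS$ acting on each coordinate separately, so it is constant by ergodicity. Thus $\pi_\A$ is irreducible.

If $\A_1=u\A u^*$, then \eqref{natural} shows that $\varphi_{\A_1}$ is the vector state of $\pi_\A(\tilde u)\xi_\A$, and the two states are equivalent. Conversely, a unitary intertwining $\pi_{\A_1}$ and $\pi_\A$ is, by normality, an isomorphism for the $\R$-$\R$ bimodule structures given by the first two legs. The vector $\xi_{\A_1}$ is $\A_1$-central. On the other hand, partition $\sS$ into graphs of partial transformations and use them to express the fourth coordinate in terms of the third. This embeds $L^2(\sS^{(4)})$ into a multiple of the bimodule $L^2(\sS^{(3)})=L^2(\R)\otimes_\A L^2(\R)$. Therefore $\A_1\prec_\R\A$, and (F1) applies.
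\end{proof}

\subsection{Rigidity on the cliques of one partition}

\begin{thm}\label{local}
Fix $1\leq k\leq p$ and let $\A\subset\R$ be a Cartan subalgebra such that $\alpha_g(\A)\sim\A$ for all $g\in\Lambda_k$. Then $\A\sim\A_S$, where $S$ is a union of cliques of $\sP_k$.
\end{thm}

\begin{proof}
Enumerate $\sP_k=\{C_1,C_2,\ldots\}$ and use the subscript $l$ for the objects attached to $C_l$ in Section \ref{groups}. Since the cardinalities $|C_l|$ are distinct, $\sum_ld_l^{-1/2}<\infty$. We have $\fB=\bigotimes_l\fB_l$ with $\fB_l=\R_l\otimes\R_l^\op\otimes\R_l\otimes\R_l^\op$. Using transposition in the standard basis on the second and fourth legs, we identify $\fB_l$ with $\mathbb B((\mathbb C^{d_l})^{\otimes4})$. For $u\in K_l$, this identifies $\tilde u$ with $u^{\otimes4}$. We omit $\pi_\A$ from the notation and put $\xi=\xi_\A$ and $\varepsilon=1/10$.

\medskip\noindent
\emph{Step 1. The vector $\xi$ is almost fixed by the groups $K_l$ with $l$ large.}
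By \eqref{natural}, Proposition \ref{complete} and Lemma \ref{dense}, Theorem \ref{continuity} applies to $\varphi_\A$. Together with \eqref{positive}, it provides $m$ such that $\varphi_\A(\tilde u)\geq1-\varepsilon^2/2$ for all $m'>m$ and all $u\in K_{m+1}\cdots K_{m'}$. This means that $\|\tilde u\xi-\xi\|\leq\varepsilon$. Averaging over $u$ gives
\begin{equation}\label{step1}
\|\Pi_{m+1}\cdots\Pi_{m'}\xi-\xi\|\leq\varepsilon\qquad\text{for all }m'>m.
\end{equation}
After increasing $m$ we may also assume that $15\sum_{l>m}d_l^{-1/2}\leq\varepsilon$. In particular, $d_l>144$ for $l>m$.

\medskip\noindent
\emph{Step 2. Only the vectors $h_l^0$ and $h_l^1$ contribute.}
By \eqref{twolegs}, the restriction of $\varphi_\A$ to two legs of $\fB_l$ is an average of product states. A product state with density matrix $\rho\otimes\rho_1$ takes the value ${\rm Tr}(\rho\rho_1^{\rm t})/d_l\leq1/d_l$ on the projection onto $\mathbb C\omega$. Hence $\|\Omega_{j,l}\xi\|\leq d_l^{-1/2}$ for $j=2,3,4$. Put $P_l=P_l^0+P_l^1$. Lemma \ref{invariants} now gives $\|(\Pi_l-P_l)\xi\|\leq15d_l^{-1/2}$ for $l>m$.

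Projections with different indices $l$ commute, so we can replace $\Pi_l$ by $P_l$ in \eqref{step1}, one index at a time, at a total cost of at most $\varepsilon$. Thus the vector $\zeta=\lim_{m'}P_{m+1}\cdots P_{m'}\xi$ satisfies
\begin{equation}\label{step2}
\|\zeta\|\leq1,\qquad\|\zeta-\xi\|\leq2\varepsilon,\qquad P_l\zeta=\zeta\quad\text{for all }l>m.
\end{equation}

\medskip\noindent
\emph{Step 3. An estimate for $E_\A$.}
For a finite word $w=(w_l)_{m<l\leq m'}$ in $\{0,1\}$, put
\[
\zeta_w=\prod_lP_l^{w_l}\zeta=\prod_lQ_l^{w_l}\zeta.
\]
The two expressions agree because $Q_l^iP_l=P_l^i$. By \eqref{step2}, there is a measure $\lambda$ of mass at most $1$ on the space of sequences $z=(z_l)_{l>m}$ in $\{0,1\}$ which gives mass $\|\zeta_w\|^2$ to the cylinder of $w$. Write $\R_{\leq m}=M_D(\mathbb C)$ and set
\[
\B_z=\R_{\leq m}\bt\bigotimes_{l>m}\D_l^{z_l}\subset\R.
\]
We claim that
\begin{equation}\label{step3}
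\|E_\A(y)\|_2^2\leq5\varepsilon+D\int\|E_{\B_z}(y)\|_2^2\,d\lambda(z)\qquad\text{for all }y\in\R\text{ with }\|y\|\leq1.
\end{equation}

By Kaplansky's density theorem we may assume that $y\in\R_{\leq m'}$ for some $m'>m$. Let $\hat y=y\otimes(y^*)^\op\otimes1\otimes1$. By \eqref{twolegs} we have $\langle\hat y\xi,\xi\rangle=\|E_\A(y)\|_2^2$. The projections $Q_l^i$ act on the last two legs, so they commute with $\hat y$. Together with \eqref{step2}, this gives
\begin{equation}\label{mixture}
\|E_\A(y)\|_2^2\leq4\varepsilon+\sum_w|\langle\hat y\zeta_w,\zeta_w\rangle|,
\end{equation}
where $w$ runs over the words indexed by $(m,m']$.

Fix such a word with $\zeta_w\neq0$. The projections $P_l^{w_l}$ are minimal in $\fB_l$. Therefore the state of $\fB_{\leq m'}$ defined by $\zeta_w/\|\zeta_w\|$ is the tensor product of a state of $\fB_{\leq m}$ with the vector states of the $h_l^{w_l}$. Let $\chi$ be the state obtained from it by replacing each $h_l^{w_l}$ with $\gamma_l^{w_l}$. By Lemma \ref{invariants}, the distance between these two states is at most $4\sum_{l>m}d_l^{-1/2}\leq\varepsilon$.

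On the first two legs, the vector state of $\gamma_l^i$ is $x_1\otimes x_2^\op\mapsto\tau(E_{\D_l^i}(x_1)E_{\D_l^i}(x_2))$. Hence $\chi(\hat y)=\chi(\hat y_w)$, where $y_w=E_{\B_z}(y)$ for any $z$ extending $w$. Moreover, the restriction of $\chi$ to one leg is the tensor product of a state of $M_D(\mathbb C)$ with the trace, so it is dominated by $D\tau$. The Cauchy--Schwarz inequality yields $|\chi(\hat y)|\leq D\|y_w\|_2^2$. Altogether,
\[
|\langle\hat y\zeta_w,\zeta_w\rangle|\leq\|\zeta_w\|^2\big(\varepsilon+D\|y_w\|_2^2\big).
\]
Substituting this into \eqref{mixture} proves \eqref{step3}.

\medskip\noindent
\emph{Step 4. Conclusion.}
By \eqref{step3}, we have $\int\|E_{\B_z}(a)\|_2^2\,d\lambda(z)\geq1/(2D)$ for every $a\in\sU(\A)$. Let $\A^{(n)}$ be an increasing sequence of finite dimensional subalgebras generating $\A$. Let $\eta_{n,z}$ be the projection of $e_{\B_z}\in L^2\langle\R,e_{\B_z}\rangle$ onto the $\A^{(n)}$-central vectors. Then
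\[
\|\eta_{n,z}\|^2=\int_{\sU(\A^{(n)})}\langle ae_{\B_z}a^*,e_{\B_z}\rangle\,da=\int_{\sU(\A^{(n)})}\|E_{\B_z}(a)\|_2^2\,da.
\]
These functions of $z$ are bounded by $1$, they decrease with $n$, and their integrals are at least $1/(2D)$. So there is $z$ with $\lim_n\|\eta_{n,z}\|>0$. For this $z$, the vectors $\eta_{n,z}$ converge to a non-zero $\A$-central vector, and thus $\A\prec_\R\B_z$.

Let $S$ be the union of the cliques $C_l$ with $l>m$ and $z_l=1$. The inclusion $\A_S\subset\B_z$ has a finite Pimsner--Popa basis, so condition (2) of Theorem \ref{corner} shows that $\A\prec_\R\A_S$. By (F1) we conclude that $\A\sim\A_S$.
\end{proof}

To control automorphisms we need a simpler version of this argument, with two legs in place of four. For $\theta\in\Aut(\R)$ define a state of $\fA\otimes\fA^\op$ by
\begin{equation}\label{psi}
\psi_\theta(x\otimes y^\op)=\tau(\theta(x)y).
\end{equation}
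Its GNS representation is $L^2(\R)$ with the left action twisted by $\theta$. Hence $\psi_\theta$ is pure, and $\psi_\theta$ and $\psi_{\theta_1}$ are equivalent exactly when $\theta=\theta_1$ in ${\rm Out}(\R)$.

\begin{prop}\label{centralizer}
Suppose that $\theta\in\Aut(\R)$ commutes with $\alpha(\Lambda_1)$ in ${\rm Out}(\R)$. Then $\theta(\A_S)\sim\A_S$ for every $S\subset I$.
\end{prop}

\begin{proof}
For $g\in\Lambda_1$, acting diagonally, the state $\psi_\theta\circ\alpha_g=\psi_{\alpha_g^{-1}\theta\alpha_g}$ is equivalent to $\psi_\theta$. Apply Theorem \ref{continuity} to the unitaries $u\otimes(u^*)^\op$. We find a finite set $F\subset I$ such that $|\tau(\theta(u)u^*)|\geq1/2$ for all Pauli unitaries $u$ supported off $F\times\{1,2,3\}$.

The Pauli unitaries in $\A_S$ form a group $\sU$ which generates $\A_S$. Every $u\in\sU$ is a product $u_0u_1$ of elements of $\sU$, where $u_0$ is supported in $F\times\{1,2,3\}$ and $u_1$ is supported off this set. Then $\|E_{\A_S}(\theta(u_0)^*\theta(u))\|_2\geq1/2$. There are only finitely many possibilities for $u_0$, so Theorem \ref{corner} gives $\theta(\A_S)\prec_\R\A_S$. Now use (F1).
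\end{proof}

\section{Cartan subalgebras of crossed products}

\subsection{Reduction to the hyperfinite factor}

Let $\Gamma$ be a non-amenable subgroup of a hyperbolic group, $\Gamma\ca(Y,\nu)$ a free pmp action, and $\beta:\Gamma\to\Aut(\R)$ a homomorphism. Assume that $\ker\beta\ca Y$ has spectral gap. Put $\Z=L^\infty(Y)$ and $\B=\R\bt\Z$, and let $\sigma$ be the diagonal action of $\Gamma$ on $\B$. We consider the crossed product
\begin{equation}\label{M}
\M=\B\rtimes\Gamma,
\end{equation}
possibly twisted by a $2$-cocycle with values in $\sU(\Z)$, and denote its canonical unitaries by $u_g$. By freeness, $\Z'\cap\M=\B$ and $\B'\cap\M=\Z$. Since the action on $Y$ is ergodic, $\M$ is a II$_1$ factor.

For tensor products, the idea of describing Cartan subalgebras by measurable fields, as in the next proof, is due to Spaas \cite{Sp18}.

\begin{thm}\label{reduction}
The map $\A\mapsto\A\bt\Z$ induces a bijection from the set of fixed points of $\beta(\Gamma)$ in $\Cart(\R)$ onto $\Cart(\M)$.
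\end{thm}

\begin{proof}
Suppose that the class of $\A$ is fixed and choose $v_g\in\sU(\R)$ with $v_g\beta_g(\A)v_g^*=\A$. The algebra $\A\bt\Z$ is maximal abelian in $\M$, regular in $\B$, and normalized by the unitaries $v_gu_g$. So it is a Cartan subalgebra of $\M$.

To prove injectivity, let $\A_1$ represent another fixed class. By (F1) there are $a_n\in\sU(\A_1)$ such that $\|E_\A(xa_ny)\|_2\to0$ for all $x,y\in\R$. The same holds for $\beta_g(a_n)$, since $\beta_g^{-1}(\A)\sim\A$. Taking $x,y$ of the form $(r\otimes f)u_g$ and using density, we get $\|E_{\A\bt\Z}(xa_ny)\|_2\to0$ for all $x,y\in\M$. Hence $\A_1\bt\Z\not\sim\A\bt\Z$.

To prove surjectivity, let $\D\subset\M$ be a Cartan subalgebra. We first show that $\D$ can be conjugated into $\B$. By Theorem \ref{PVhyp} we have $\D\prec_\M\B$, and (F2) gives $\Z\prec_\M\D$. Thus there are a projection $q\in\D$, a unital normal $*$-homomorphism $\theta:\Z\to\D q$ and a non-zero partial isometry $v$ such that $\theta(x)v=vx$ for all $x\in\Z$. The projection $vv^*$ lies in $\theta(\Z)'\cap q\M q$, in which $\D q$ is maximal abelian. By (F3) we may assume that $vv^*\in\D$. Then $f=v^*v\in\B$, and $\D_0=v^*\D v$ is a Cartan subalgebra of $f\M f$ containing $\Z f$. Hence $\D_0\subset f\B f$.

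By ergodicity and (F3), every non-zero projection of $\B$ dominates a non-zero projection which is equivalent in $\B$ to a projection in some $\sigma_g(\D_0)$. A maximality argument gives partial isometries $w_j\in\B u_{g_j}$ with $w_j^*w_j\in\D_0$ and $\sum_jw_jw_j^*=1$. Then $\bigoplus_jw_j\D_0w_j^*$ is a Cartan subalgebra of $\M$ contained in $\B$. It is unitarily conjugate to $\D$ by (F1). So we may assume that $\Z\subset\D\subset\B$, and we write
\[
\D=\int_Y^\oplus\A_y\,d\nu(y),
\]
where the $\A_y\subset\R$ are maximal abelian.

Let $u=\sum_gb_gu_g$ be the Fourier expansion of a unitary normalizing $\D$. Then $b_gu_ga=(uau^*)b_gu_g$ for all $a\in\D$. As $\D$ is maximal abelian, $b_g$ is the product of an element of $\D$ and a partial isometry in $\B$ which conjugates a corner of $\sigma_g(\D)$ onto a corner of $\D$. Fix $g$ and let $u$ run through a countable dense subgroup of the normalizer. The resulting elements $b_g$ span a dense subspace of $L^2(\B)$, so their values at almost every $y$ span a dense subspace of $L^2(\R)$. For $g=1$ this shows that almost every $\A_y$ is a Cartan subalgebra of $\R$. For general $g$ it shows, together with (F1), that
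\begin{equation}\label{field}
\A_{gy}\sim\beta_g(\A_y)\qquad\text{for almost every }y\in Y.
\end{equation}

The family $y\mapsto\varphi_{\A_y}$ is measurable. Indeed, choose partial isometries $w_j\in\B$ normalizing $\D$ with $L^2(\B)=\bigoplus_jw_jL^2(\D)$, and use their values at $y$ in \eqref{intrinsic}. By \eqref{field} and Proposition \ref{complete}, we can apply Theorem \ref{constant} to $\ker\beta\ca Y$. We obtain a Cartan subalgebra $\A\subset\R$ such that $\A_y\sim\A$ for almost every $y$. Its class is fixed by \eqref{field}. A measurable choice of conjugating unitaries gives $\D\sim\A\bt\Z$.
\end{proof}

\subsection{The action of the automorphism group}

\begin{thm}\label{automorphisms}
Let $\Gamma\ca Y$ be the action of Theorem \ref{PVfree}, let $\beta:\Gamma\to\Aut(\R)$ be a homomorphism which is trivial on $\langle a,b\rangle$, and let $\M$ be the untwisted crossed product \eqref{M}. Let $\A\subset\R$ be a Cartan subalgebra whose class is fixed by $\beta(\Gamma)$, and let $\Theta\in\Aut(\M)$.

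Then $\Theta(\A\bt\Z)\sim\theta(\A)\bt\Z$ for some $\theta\in\Aut(\R)$ which commutes with $\beta(\Gamma)$ in ${\rm Out}(\R)$.
\end{thm}

\begin{proof}
We are free to compose $\Theta$ with inner automorphisms. By Theorem \ref{reduction} we may assume that $\D:=\Theta(\A\bt\Z)$ equals $\A_1\bt\Z$, where the class of $\A_1$ is fixed. Both $\Z$ and $\Z_1=\Theta(\Z)$ are contained in $\D$. By the first paragraph of the previous proof, the unitaries normalizing both $\D$ and $\Z$ span a dense subspace of $\M$. Applying $\Theta$ to the same statement for $\A\bt\Z$, we see that this is also true for $\D$ and $\Z_1$.

\medskip\noindent
\emph{Step 1. There is a non-zero projection $f\in\D$ with $\Z f=\Z_1f$.}
Theorem \ref{PVhyp} gives $\Theta(\B)\prec_\M\B$, so $\Z\prec_\M\Z_1$ by (F2). Take a $*$-homomorphism $\rho:\Z\to\Z_1$ and $v\neq0$ with $\rho(x)v=vx$ for all $x\in\Z$. Choose a unitary $u$ normalizing $\D$ and $\Z$ such that $E_\D(vu^*)\neq0$, and let $f_0$ be the support of this element. Then $uxu^*f_0=\rho(x)f_0$ for all $x\in\Z$, so $\Z f_0\subset\Z_1f_0$. By symmetry there is a non-zero projection $f_1\in\D$ with $\Z_1f_1\subset\Z f_1$.

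Since $\M$ is a factor, there is a unitary $w$ normalizing $\D$ and $\Z$ with $f_0wf_1\neq0$. Next, there is a unitary $w_1$ normalizing $\D$ and $\Z_1$ with $E_\D(f_0wf_1w_1^*)\neq0$. Let $f$ be the support of the last element. Then $f\leq f_0$, $f\leq wf_1w^*$, and $wxw^*f=w_1xw_1^*f$ for all $x\in\D$. Therefore
\[
\Z_1f=w\Z_1w^*f\subset w\Z w^*f=\Z f\subset\Z_1f.
\]

\medskip\noindent
\emph{Step 2. After an inner perturbation, $\Theta$ is the identity on $\Z$.}
Put $q=\Theta^{-1}(f)\in\B$. Let $Y_1,Y_2\subset Y$ be the sets given by the central supports of $q$ and $f$ in $\B$. Since $\Theta(\Z q)=\Z f$, there is a non-singular isomorphism $\psi:Y_1\to Y_2$ with $\Theta(x)f=(x\circ\psi^{-1})f$ for all $x\in\Z$. Because $\R$ is a factor, the spectral measure class of the $\Z$-$\Z$ bimodule $qL^2(\M)q$ is the canonical measure class on the orbit equivalence relation restricted to $Y_1$. The same holds for $f$ and $Y_2$. As $\Theta(q\M q)=f\M f$, it follows that $\psi$ is an isomorphism between these two restrictions.

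By Theorem \ref{PVfree}, $\psi$ agrees with some $g\in\Gamma$ on a non-negligible set $Y_0\subset Y_1$. Then $f1_{gY_0}u_g$ is a non-zero element of
\[
J=\{v\in\M:\Theta(x)v=vx\text{ for all }x\in\Z\}.
\]
The space $J$ is a right $\B$-module and $\Theta(u_h)Ju_h^*=J$ for all $h\in\Gamma$. Its right support is thus a non-zero $\Gamma$-invariant projection in $\Z$, so it equals $1$. Let $\N$ be the relative commutant of $\{{\rm diag}(\Theta(x),x):x\in\Z\}$ in $M_2(\M)$. Its diagonal corners are $\Theta(\B)$ and $\B$, and its upper right corner is $J$. Hence the center of $\N$ consists exactly of the matrices ${\rm diag}(\Theta(x),x)$, $x\in\Z$. Since $\Theta$ preserves the trace, the two diagonal matrix units have the same center valued trace in $\N$. So they are equivalent in $\N$, which means that $J$ contains a unitary.

\medskip\noindent
\emph{Step 3. Conclusion.}
Assume now that $\Theta$ is the identity on $\Z$. Then $\Theta(\B)=\B$ and $\Theta(u_g)\in\sU(\B)u_g$ for all $g$. Hence $\Theta|_\B$ is given by a measurable field $\theta_y\in\Aut(\R)$ such that
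\[
\theta_{gy}\beta_g=\beta_g\theta_y\quad\text{in }{\rm Out}(\R),\qquad\text{for all }g\in\Gamma\text{ and almost all }y\in Y.
\]
Apply Theorem \ref{constant} to $\langle a,b\rangle\ca Y$ and the pure states $\psi_{\theta_y}$ of \eqref{psi}. We find $\theta\in\Aut(\R)$ such that $\theta_y=\theta$ in ${\rm Out}(\R)$ for almost every $y$. Then $\theta$ commutes with $\beta(\Gamma)$ in ${\rm Out}(\R)$. A measurable choice of unitaries conjugates $\Theta(\A\bt\Z)$ to $\theta(\A)\bt\Z$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{B}]
Take the action $\alpha$ of $\Lambda$ defined by \eqref{action}. By Lemma \ref{product}, the admissible sets give fixed classes, and two of them give the same class exactly when they differ by a finite set.

Conversely, suppose that the class of $\A$ is fixed. For each $1\leq k\leq p$, Theorem \ref{local} gives a union $S_k$ of cliques of $\sP_k$ such that $\A\sim\A_{S_k}$. By Lemma \ref{product}(1), all the sets $S_1\triangle S_k$ are finite. Hence $S_1$ splits only finitely many cliques of each partition. By Lemma \ref{product}(3), only finitely many arrows leave $S_1$. Thus $S_1$ is admissible.
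\end{proof}

For the property (T) examples we use the wreath-like products of Chifan, Ioana, Osin and Sun. The statement we need is recorded in \cite[Corollary 3.1]{CDD25}.

\begin{thm}[\cite{CIOS23}]\label{wreath}
Let $G$ be an icc hyperbolic group and let $g\in G$ have infinite order. There is $n\geq1$ such that the normal closure $N$ of $g^n$ has the following properties. The group $G/N$ is icc and hyperbolic, and $N/[N,N]=\bigoplus_{j\in J}\mathbb Z$, where conjugation permutes the summands according to a transitive action $G/N\ca J$ with finite stabilizers.
\end{thm}

\begin{proof}[Proof of Theorem \ref{C}]
Let $\Gamma\ca Y$ be as in Theorem \ref{PVfree}. Choose a surjection $\Gamma\to\Lambda$ which kills $a$ and $b$, and let $\beta$ be its composition with $\alpha$. Let $\M$ be the untwisted crossed product \eqref{M}. Theorems \ref{B} and \ref{reduction} give the required bijection from $\Adm(\sG)$ onto $\Cart(\M)$. By Theorem \ref{automorphisms} and Proposition \ref{centralizer}, every automorphism of $\M$ fixes every class.

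Now assume that $\sG$ is finitely based. By \cite[Theorem 6.7]{Sh00}, $\Lambda$ is a quotient of a finitely presented property (T) group. By \cite[Theorem 1.1]{OW07}, the latter is a quotient of a torsion-free hyperbolic group $G$ by a normal subgroup with property (T). Thus $G$ has property (T). It is non-elementary, and hence icc. Since $\Lambda$ has torsion, the kernel of $G\to\Lambda$ contains an element $g\neq1$. Take $N$ as in Theorem \ref{wreath} and put $W=G/[N,N]$ and $\Gamma=G/N$. We have surjections $W\to\Gamma\to\Lambda$, through which $W$ and $\Gamma$ act on $\R$. Denote the action of $\Gamma$ by $\beta$ and define
\[
\M=\R\rtimes W.
\]
This is a twisted crossed product of the form \eqref{M}, where $Y$ is the Pontryagin dual of $\bigoplus_J\mathbb Z$.

We check the assumptions on $\Gamma\ca Y$. The kernel of $\Gamma\ca J$ is a finite normal subgroup, so it is trivial. Hence the fixed point set in $Y$ of a non-trivial element of $\Gamma$ lies in the kernel of a character of infinite order, and it is negligible. Next, $\Lambda$ has infinite torsion subgroups, so it is not hyperbolic. The kernel of $\Gamma\to\Lambda$ is therefore a non-trivial normal subgroup of an icc hyperbolic group, and so $\ker\beta$ is non-amenable. The non-zero elements of $\bigoplus_J\mathbb Z$ have finite stabilizers in $\Gamma$, so $\ker\beta\ca Y$ has spectral gap. Theorems \ref{B} and \ref{reduction} again identify $\Cart(\M)$ with $\Adm(\sG)$.

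It remains to prove that $\M$ has property (T) in the sense of \cite{CJ85}. First, $V\rtimes W$ has property (T). Indeed, since $W$ has property (T), a representation of $V\rtimes W$ with almost invariant vectors has almost invariant vectors that are fixed by $W$. They lie in the subspace fixed by the normal subgroup $\ker(W\to\Lambda)$. This subspace is a representation of $V\rtimes\Lambda$, so it has a non-zero invariant vector by Lemma \ref{based}. Now the Pauli unitaries and the canonical unitaries of $W$ generate $\M$, and by \eqref{action} they generate a group whose quotient by $\{\pm1\}$ is $V\rtimes W$. So $V\rtimes W$ acts by conjugation on every $\M$-$\M$ bimodule, and its invariant vectors are the central vectors. Therefore a bimodule with almost central vectors has a non-zero central vector.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{poset} and Theorem \ref{C}, it suffices to find a countable partially ordered set $T$ which has a least element, a greatest element, and exactly $\kappa$ lower sets. For finite $\kappa$ take a chain with $\kappa-1$ elements. For $\kappa=\aleph_0$ take $\mathbb N\cup\{\infty\}$. For $\kappa=2^{\aleph_0}$ adjoin a least and a greatest element to a countably infinite antichain.
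\end{proof}

\begin{proof}[Proof of Corollary \ref{Dcor}]
Apply Proposition \ref{poset} to an antichain $T$ with $k$ elements. By Theorem \ref{B}, the fixed points of $\Lambda$ in $\Cart(\R)$ are the $2^k$ classes of the algebras $\A_{L\times\mathbb N}$, $L\subset T$. For $L\subset T$, let $h_L\in\Aut(\R)$ exchange $X_{i,a}$ and $Z_{i,a}$ for $i\in L\times\mathbb N$, and fix them for all other $i$. The group $H=\{h_L:L\subset T\}$ permutes these $2^k$ classes transitively. So they are also the fixed points of the countable group $G<\Aut(\R)$ generated by all $h\alpha(\Lambda)h^{-1}$, $h\in H$.

Let $\Gamma$ be the free group on the set $G$, let $\beta:\Gamma\to G$ be the canonical surjection, and let $\Gamma\ca Y=[0,1]^\Gamma$ be the Bernoulli action. The group $\ker\beta$ is non-amenable, so it acts on $Y$ with spectral gap. By Theorem \ref{reduction}, the untwisted crossed product \eqref{M} has exactly $2^k$ Cartan subalgebras up to unitary conjugacy. Finally, $H$ acts on $G$ by conjugation, hence on $\Gamma$ and on $Y$. These actions are compatible with its action on $\R$. Thus $H$ acts on $\M$ by automorphisms, and it is transitive on $\Cart(\M)$.
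\end{proof}

\end{document}
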